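\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\frakA}{\mathfrak{A}}
\newcommand{\muGF}{\ensuremath{\mu\mathsf{GF}}}
\newcommand{\UP}{\textsf{GNFP-UP}}
\newcommand{\GNTC}{\textsf{GNTC}}
\newcommand{\LFP}{\mathsf{LFP}}
\newcommand{\GFP}{\mathsf{GFP}}
\newcommand{\FP}{\mathsf{FP}}
\newcommand{\TC}{\mathsf{TC}}
\newcommand{\gdd}{\mathsf{gdd}}
\newcommand{\tp}{\mathrm{tp}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Finite Satisfiability for Guarded Fixpoint Logic\\ with Unguarded Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that finite satisfiability is decidable for guarded negation fixpoint
logic with unguarded parameters. It is 2ExpTime-complete for guarded fixpoint
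logic combined with guarded negation transitive closure logic, and
ExpTime-complete for PDL with converse and loop. \\
{\it Keywords} guarded fixpoint logic, guarded negation, dynamic logic,
finite satisfiability
\end{abstract}


\section{Introduction}

\emph{Guarded fixpoint logic} (\muGF), due to Gr\"adel and
Walukiewicz~\cite{GW99}, has satisfiable sentences without finite models.
B\'ar\'any and Boja\'nczyk~\cite{BB12} proved that its finite satisfiability
problem is {\sc 2ExpTime}-complete, and B\'ar\'any, ten Cate and
Segoufin~\cite{BCS15} carried this over to guarded negation fixpoint logic.
Neither logic allows parameters in fixpoints, and neither can define transitive
closure. Benedikt, Bourhis and Vanden Boom~\cite{BBV16} lifted the restriction.
Their \emph{guarded negation fixpoint logic with unguarded parameters} (\UP) is
decidable over arbitrary structures. It subsumes guarded negation transitive
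closure logic (\GNTC)~\cite{FFN26}, propositional dynamic logic with
intersection and converse (ICPDL)~\cite{GLL09}, and PDL with loop~\cite{Dan84}.

Over finite structures, decidability has been open even for the last and weakest
of these logics; see \cite[\S7]{GLL09}, \cite{FFN26} and the account
in~\cite{BS26}. The closest result is that of Bednarczyk and
Swoboda~\cite{BS26}. They obtain {\sc ExpTime}-completeness for PDL with converse
and loop when every negated non-atomic loop has the form $\mathrm{loop}(\pi^+)$.
Finite entailment of one-way conjunctive regular path queries under
$\mathcal{ALC}$ ontologies is also known to be decidable~\cite{GGIM22}.
We prove decidability for all of \UP.

\begin{maintheorem} \label{thm_main}
The finite satisfiability problem is
\begin{enumerate} \setlength{\itemsep}{-0.2em}
\item[(a)] decidable for \UP;
\item[(b)] {\sc 2ExpTime}-complete for conjunctions of a \muGF\ sentence and a
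  \GNTC\ sentence, over relational signatures;
\item[(c)] {\sc ExpTime}-complete for PDL with converse and loop.
\end{enumerate}
\end{maintheorem}

Part (b) extends the theorem of~\cite{BB12} at no cost in complexity. It places
in {\sc 2ExpTime} both finite satisfiability of ICPDL and finite entailment of
unions of conjunctive two-way regular path queries from \muGF\ sentences.
The lower bounds in (b) and (c) are inherited from the guarded
fragment~\cite{Gr99} and from PDL~\cite{FL79}, which have the finite model
property.

The running time in (a) is a tower of exponentials of polynomial height. No
elementary bound is possible: \UP\ expresses non-containment of nested
monadically defined queries~\cite{BBV16}, which always has finite witnesses and
is non-elementary~\cite{BKR15}. We do not obtain finite analogues of the finer
bounds of~\cite{BBV16} in terms of parameter depth.

There are three steps in the proof of (a):
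\begin{enumerate} \setlength{\itemsep}{-0.2em}
\item[i.] a reduction to a universal fixpoint sentence about graphs in which
  every node has successors, through a cyclic variant of the tabloids
  of~\cite{BB12};
\item[ii.] certificates for universal sentences, written on trees of fixed height;
\item[iii.] the Graham--Rothschild theorem~\cite{GR71}, which turns the absence
  of finite models into a finite, checkable refutation.
\end{enumerate}
Using a Ramsey theorem to make a function depend on types alone is the method of
canonical functions~\cite{BPT13}; see also~\cite{KKOT15}. For (b) and (c) we
follow step i.\ with a reduction to~\cite{BB12}, whose correctness rests on a
theorem of Herwig and Lascar~\cite{HL00}. The three results taken from
\cite{BB12,GR71,HL00} are stated below, and only their statements are needed.

\paragraph*{Outline of the paper}
Section~\ref{sec_logic} defines the logics. Section~\ref{sec_tabloids} contains
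the reduction to graphs, Section~\ref{sec_trees} the combinatorics of trees, and
Section~\ref{sec_cert} the certificates. Part (a) is proved in
Section~\ref{sec_alg}, and parts (b) and (c) in Section~\ref{sec_tc}.


\section{Fixpoint logics with parameters} \label{sec_logic}

Structures are nonempty. Signatures are finite and, except in
Section~\ref{sec_tc}, may contain constants. An \emph{atom} $\alpha$ has the form
$R(\bar t)$ or $t=t'$. A tuple is \emph{guarded} if its components, values of
constants aside, all coincide or all occur in one fact. This is expressed by a
positive existential formula $\gdd(\bar x)$. The formulas of \UP\ are
\[
 \varphi ::= \alpha \mid X(\bar t) \mid \varphi\land\varphi \mid \varphi\lor\varphi
   \mid \exists x\,\varphi \mid \alpha\land\lnot\varphi
   \mid [\FP\,X,\bar x.\ \gdd(\bar x)\land\varphi](\bar t),
\]
where we allow $\FP$ to be either $\LFP$ or $\GFP$. Each fixpoint variable $X$
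comes with its tuple $\bar x$ of distinct variables and a disjoint tuple $\bar z$
of \emph{parameters}. The body of its fixpoint has free variables among
$\bar x\bar z$, does not quantify $\bar z$, and uses $X$ only under an even
number of negations. The parameters count as free variables of $X(\bar t)$ and of
the fixpoint formula. In $\alpha\land\lnot\varphi$, every free variable of
$\varphi$ must occur in $\alpha$. The semantics is the usual one.

An occurrence of a subformula in a sentence is \emph{positive} or
\emph{negative} according to the parity of the number of negations above it. A
fixpoint variable has the sign of its fixpoint. \emph{Admissible} sentences are
defined like \UP\ sentences, except that positive negations and positive
fixpoints may omit their guards $\alpha$ and $\gdd(\bar x)$. A \muGF\ sentence in
negation normal form is built from literals and fixpoint variables by $\land$,
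$\lor$, parameter-free fixpoints, and quantifications
$\exists\bar y(\alpha\land\psi)$ and $\forall\bar y(\alpha\to\psi)$, where
$\alpha$ contains all free variables of $\psi$. It is admissible once the latter
is written $\lnot\exists\bar y(\alpha\land\lnot\psi)$.

The logic \GNTC\ has, in place of fixpoints, reflexive transitive closures
$[\TC_{\bar x,\bar y}\,\psi](\bar s,\bar t)$. Here the free variables of $\psi$
are among $\bar x\bar y$, and $\psi$ has a conjunct guarding $\bar x$ and a
conjunct guarding $\bar y$, each an existentially quantified atom. The standard
translation takes ICPDL into \GNTC, with guards $x=x$.

\begin{theorem}[{\cite{BB12}, building on \cite{Boj02}}] \label{thm_BB}
Finite satisfiability is in {\sc ExpTime} for \muGF\ sentences whose subformulas
have a bounded number of free variables.
\end{theorem}

\paragraph*{Universal formulas}
A \emph{graph} is a structure with unary relations $P$ and binary relations $E$.
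It is \emph{serial} if every node has an $E$-successor for every $E$. The
\emph{universal formulas} are
\[\begin{array}{rcl}
 \psi &::=& P(x)\mid\lnot P(x)\mid\lnot E(x,y)\mid x\neq y\mid X(x)\mid{}\\[0.3em]
      &   & \psi\land\psi\mid\psi\lor\psi\mid\forall x\,\psi\mid[\FP\,X,x.\,\psi](y).
\end{array}\]
Their fixpoints are monadic, with arbitrary parameters and no guards.


\section{Tabloids with cycles} \label{sec_tabloids}

\begin{proposition} \label{prop_reduction}
From an admissible sentence $\varphi$ one can compute a universal sentence
$\Psi_\varphi$ such that $\varphi$ has a finite model if and only if
$\Psi_\varphi$ has a finite serial model.
\end{proposition}

As in~\cite{BB12}, nodes will describe tuples and edges will describe how tuples
overlap. On a graph with cycles these descriptions may clash, but a universal
sentence can forbid that. Equality is treated as a reachability relation, as it
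is in the reduction to unary negation in~\cite{FFN26}.

\paragraph*{A structure from a graph}
Let $V$ be the set of first-order variables and constants of $\varphi$; we may
assume that it contains a variable. A \emph{substitution} is a map $s:V\to V$
fixing the constants. Our graphs have a unary relation $P_\alpha$ for each atom
$\alpha$ over $V$, a binary relation $E_s$ for each substitution, and a binary
relation $E_\varepsilon$ for each positive subformula
$\varepsilon=\exists y\,\psi$.

For a graph $G$, let $\approx$ be the least equivalence on $G\times V$ such that
\begin{itemize} \setlength{\itemsep}{-0.2em}
\item $(u,t)\approx(u,t')$ if $P_{t=t'}(u)$;
\item $(u,c)\approx(v,c)$ for every constant $c$;
\item $(v,t)\approx(u,s(t))$ if $E_s(u,v)$;
\item $(v,t)\approx(u,t)$ if $E_{\exists y\psi}(u,v)$ and $t$ is not $y$.
\end{itemize}
The elements of $\frakA(G)$ are the classes $[u,t]$. A constant $c$ denotes
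$[u,c]$, and the facts are the $R([u,t_1],\dots,[u,t_r])$ with
$P_{R(t_1,\dots,t_r)}(u)$. Each node $u$ defines a valuation
$[u]:t\mapsto[u,t]$, and $P_\alpha(u)$ implies that $\alpha$ holds under $[u]$.
If the converse always holds too, $G$ is \emph{faithful}. A \emph{tabloid} is a
finite, serial, faithful graph. Every tabloid has the following property.
\begin{quote}
$(*)$ For each guarded tuple $\bar a$ of $\frakA(G)$ and each equally long tuple
$\bar x$ of distinct variables, some node $u$ has $[u](\bar x)=\bar a$.
\end{quote}
Indeed, the components of $\bar a$ all occur at one node, and a substitution edge
moves them into position.

The relation $(u,t)\approx(v,t')$ is defined by a positive existential
simultaneous monadic least fixpoint, with parameter $u$ and one component for
each member of $V$. After unnesting the components by Beki\'c's principle, its
negation is a universal formula. Hence universal formulas may use $\approx$ in
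the premise of an implication. In particular, faithfulness is a universal
sentence. It is the universal closure of the implications
\[
 (u,t)\approx(u,t')\to P_{t=t'}(u),\qquad
 P_{R(\bar t)}(u)\land\textstyle\bigwedge_i (u,t_i)\approx(v,t'_i)\to P_{R(\bar t')}(v).
\]

\paragraph*{Translating the sentence}
For each variable $x\in V$ we use a node variable $\dot x$, which stands for the
element $[\dot x,x]$. We write $u.x\approx t$ for $(u,x)\approx(\dot t,t)$ if $t$
is a variable, and for $(u,x)\approx(u,t)$ if $t$ is a constant. The notation
extends to tuples. The formula $[E]\theta$ says of $u$ that all its
$E$-successors satisfy $\theta$.

A positive subformula $\psi$ is translated into $\psi^+(u)$, which asserts $\psi$
under $[u]$. A negative subformula $\psi$ is translated into $\psi^-$, which
denies $\psi$ under $x\mapsto[\dot x,x]$. The first translation preserves $\land$
and $\lor$, and the second exchanges them. The other positive clauses are
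\begin{align*}
 \alpha^+ &= P_\alpha(u), &
 X(\bar t)^+ &= [E_{\bar x:=\bar t}]\,X,\\
 (\exists y\,\psi)^+ &= [E_{\exists y\psi}]\,\psi^+, &
 ([\FP\,X,\bar x.\,\psi](\bar t))^+ &= [E_{\bar x:=\bar t}]\,[\FP\,X,u.\,\psi^+],
\end{align*}
and $(\lnot\psi)^+=\forall\dot{\bar x}\,(u.\bar x\approx\bar x\to\psi^-)$, where
$\bar x$ lists the free variables of $\psi$. In the negative clauses, $\bar y$
lists the variables of $\alpha$ and $\FP^d$ is the dual of $\FP$:
\begin{align*}
 \alpha^- &= \forall u\,(u.\bar y\approx\bar y\to\lnot P_\alpha(u)),\\
 (\alpha\land\lnot\psi)^- &= \forall u\,(u.\bar y\approx\bar y\land P_\alpha(u)\to\psi^+(u)),\\
 (\exists x\,\psi)^- &= \forall\dot x\,\psi^-,\\
 Y(\bar t)^- &= \forall u\,(u.\bar x\approx\bar t\to Y(u)),\\
 ([\FP\,Y,\bar x.\,\psi](\bar t))^- &= \forall u\,\bigl(u.\bar x\approx\bar t\to
   [\FP^d\,Y,v.\,\forall\dot{\bar x}\,(v.\bar x\approx\bar x\to\psi^-)](u)\bigr).
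\end{align*}
The sentence $\Psi_\varphi$ is the conjunction of faithfulness and
$\forall u\,\varphi^+(u)$.

\begin{proof}[Proof of Proposition~\ref{prop_reduction}]
A fixpoint can be computed for all values of its parameters at once, as a
relation on $\bar x\bar z$. We read positive fixpoint variables in this way, and
negative ones as relations on $\bar x$.

\emph{From a tabloid to a model.} Let $G$ be a tabloid. Let $I$ and $J$ interpret
the fixpoint variables in $\frakA(G)$ and in $G$ so that, for positive $X$ and
negative $Y$,
\begin{equation} \label{eq_IJ}
 u\in J(X)\Rightarrow[u](\bar x\bar z)\in I(X),\qquad
 u\in J(Y)\Rightarrow[u](\bar x)\notin I(Y),
\end{equation}
and each $I(Y)$ consists of guarded tuples. We show by induction that $\psi^+(u)$
implies that $\psi$ is true under $[u]$, and $\psi^-$ implies that $\psi$ is
false under $x\mapsto[\dot x,x]$.

For positive $\exists y\,\psi$ and $X(\bar t)$, the successor in question exists
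by seriality. Its valuation agrees with $[u]$ off $y$, or is obtained from $[u]$
by the substitution, respectively. For positive $\lnot\psi$, instantiate every
$\dot x$ by $u$. For negative $\exists x\,\psi$, every element is of the form
$[\dot x,x]$ by $(*)$. If a negative $\alpha$, $\alpha\land\lnot\psi$ or
$Y(\bar t)$ is true, then the values concerned form a guarded tuple. The node
supplied by $(*)$ falsifies the translation, by faithfulness, the induction
hypothesis and (\ref{eq_IJ}). For a fixpoint, the induction hypothesis shows that
corresponding stages of the two iterations satisfy (\ref{eq_IJ}); the iteration
of a negative $\GFP$ may be started at the set of guarded tuples. So the
fixpoints satisfy (\ref{eq_IJ}), and we conclude as for $X(\bar t)$ and
$Y(\bar t)$. The remaining cases are immediate. Thus $G\models\Psi_\varphi$
implies $\frakA(G)\models\varphi$.

\emph{From a model to a tabloid.} Let $\frakA$ be a finite model of $\varphi$.
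Since parameters count as free variables, a position of the evaluation game
consists of a subformula and values for its free variables. This is a parity
game, so the verifier has a positional winning strategy. For each positive
$\varepsilon=\exists y\,\psi$, the strategy gives a witness function
$f_\varepsilon$ depending only on the free variables of $\varepsilon$. The
sentence remains true in the \emph{Skolem semantics}, where each such
$\varepsilon$ is evaluated by setting $y$ to $f_\varepsilon$. In this semantics
too, the truth of a subformula depends only on its free variables.

Let the nodes of $G$ be all valuations $u:V\to\frakA$ that respect the constants.
Let $P_\alpha(u)$ hold if $\alpha$ is true under $u$. The only $E_s$-successor of
$u$ is $u\circ s$, and its only $E_\varepsilon$-successor is
$u[y\mapsto f_\varepsilon(u)]$. Then $(u,t)\approx(v,t')$ if and only if
$u(t)=v(t')$. For the `if' part, substitute $t$, respectively $t'$, for all
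variables. Thus $G$ is a tabloid, and $\frakA(G)$ can be identified with $\frakA$.

For this $G$ and the Skolem semantics, the induction above goes through with all
implications reversed, including those in (\ref{eq_IJ}), and with no condition of
guardedness on $I(Y)$. Indeed, the clauses with $[E]$ now refer to exactly the
intended valuation. In each other clause, every instance of the premise gives the
intended values to the variables that matter. For $(\alpha\land\lnot\psi)^-$ this
is because $\alpha$ contains all free variables of $\psi$. Hence
$G\models\Psi_\varphi$.
\end{proof}


\section{Trees and their types} \label{sec_trees}

Write $[N]=\{1,\dots,N\}$. A surjection $h:[N]\to[M]$ is \emph{rigid} if the
values $1,\dots,M$ make their first appearances in this order. Rigid surjections
are closed under composition.

\begin{theorem}[\cite{GR71}] \label{thm_GR}
For all $r\leq M$ and $d$ there is $N$ with the following property. For every
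$d$-colouring of the rigid surjections $[N]\to[r]$ there is a rigid surjection
$h:[N]\to[M]$ such that $f\circ h$ has the same colour for all rigid surjections
$f:[M]\to[r]$.
\end{theorem}

The \emph{outline} of a word is the list of its distinct letters in order of
first appearance. A word is given by its outline and a rigid surjection. Applying
Theorem~\ref{thm_GR} for $r=1,\dots,M$ in turn, with one colour component for
each outline of length $r$, we obtain the following form.
\begin{quote}
(GR) For all $M,d$ and every finite alphabet $\Sigma$ there is $N$ such that each
$\tau:\Sigma^N\to[d]$ admits a rigid surjection $h:[N]\to[M]$ for which
$\tau(w\circ h)$ depends only on the outline of $w\in\Sigma^M$.
\end{quote}

\paragraph*{Types}
Until the end of Section~\ref{sec_alg}, a \emph{tree} is finite and ordered, and
has all its leaves at a given depth $m$. Its vertices are called
\emph{addresses}. A \emph{morphism} $g:T\to S$ sends the root to the root, and
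maps the children of each address $\omega$ onto those of $g(\omega)$ by a rigid
surjection. Let $S_M$ be the tree whose inner addresses all have $M$ children.
Every tree is a morphic image of $S_M$ for all large $M$.

Let $\chi$ label the addresses of a tree by members of a finite set $C$. Its
\emph{type} $\tp(\chi)$ is defined by recursion on the height. It consists of the
label of the root and the outline of the sequence of types of the immediate
subtrees. A tuple of labellings is regarded as one labelling by tuples. There are
finitely many types, and each can be drawn as a labelled tree of that type. If
$g:T\to S$ is a morphism and $\chi$ labels $S$, then the \emph{pullback} $\chi g$
has the same type as $\chi$, by induction on the height.

\begin{lemma} \label{lem_amalgam}
If labellings $\chi_1$ of $T_1$ and $\chi_2$ of $T_2$ have the same type, there
are morphisms $g_i:T\to T_i$ from a common tree with $\chi_1g_1=\chi_2g_2$.
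\end{lemma}
\begin{proof}
We use induction on the height, height $0$ being trivial. Let
$\tau_1,\dots,\tau_r$ be the common outline at the root. Let $i_c$ and $j_c$ be
the first children of type $\tau_c$ in $T_1$ and $T_2$, and put
$i_{r+1}=j_{r+1}=\infty$. We list pairs of children of equal type. For
$c=1,\dots,r$, first list $(i_c,j_c)$. Then list, in order, each child $i$ with
$i_c<i<i_{c+1}$, paired with the first child of its type in $T_2$. Then do the
same for each child $j$ with $j_c<j<j_{c+1}$. The partners used in these last two
groups have been listed before, so both projections of the list are rigid
surjections. The immediate subtrees of $T$ are those given by the induction
hypothesis for the listed pairs.
\end{proof}

\begin{lemma} \label{lem_ramsey}
For all $M,d$ and every finite $C$ there is a tree $T$ such that each
$\sigma:C^T\to[d]$ admits a morphism $g:T\to S_M$ for which $\sigma(\chi g)$
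depends only on the type of $\chi\in C^{S_M}$.
\end{lemma}
\begin{proof}
Again we use induction on the height. The tree $S_M$ has $M$ immediate subtrees,
all copies of one tree $S'$. Let $\Sigma$ be the set of types of labellings of
$S'$, and take $N$ from (GR) for $\Sigma$, $M$ and $d^{|C|}$ colours. Choose
$T_1,\dots,T_N$ in this order by the induction hypothesis. The colours for $T_j$
are the functions
\[
 C\times C^{T_1}\times\dots\times C^{T_{j-1}}\times(C^{S'})^{N-j}\to[d].
\]
Let $T$ have the immediate subtrees $T_1,\dots,T_N$.

Given $\sigma$, choose morphisms $g_j:T_j\to S'$ in the order $j=N,\dots,1$. To
choose $g_j$, apply the property of $T_j$ to the colouring that sends
$\xi\in C^{T_j}$ to
\[
 (c,\xi_1,\dots,\xi_{j-1},\chi_{j+1},\dots,\chi_N)\mapsto
 \sigma(c,\xi_1,\dots,\xi_{j-1},\xi,\chi_{j+1}g_{j+1},\dots,\chi_Ng_N).
\]
Changing one argument at a time, we see that
$\sigma(c,\chi_1g_1,\dots,\chi_Ng_N)$ depends only on $c$ and the types of the
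$\chi_j$. This defines $\tau:\Sigma^N\to[d]^C$. Take $h$ from (GR), and let $g$
send $T_j$ by $g_j$ to the $h(j)$-th copy of $S'$. If $\chi$ has root label $c$
and the types of its immediate subtrees spell $w$, then
$\sigma(\chi g)=\tau(w\circ h)(c)$. This depends only on $c$ and the outline
of $w$.
\end{proof}


\section{Certificates} \label{sec_cert}

Fix a universal sentence $\Psi$ in which no variable is bound twice. We assign
\emph{depths} to its variables and occurrences of subformulas. The sentence has
depth $0$, and the connectives do not change depth. If $\forall x\,\psi$ has
depth $i$, then $x$ and $\psi$ have depth $i+1$. If $[\FP\,X,x.\,\psi](y)$ has
depth $i$, then $X$ has depth $i+1$, while $x$ and $\psi$ have depth $i+2$. The
height $m$ of our trees is the largest depth. An address should be thought of as
a choice of elements for first-order variables and of stages for fixpoint
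variables.

\paragraph*{Certificates and their points}
A \emph{certificate} $\gamma$ labels each address of a tree with a set of
subformulas of the same depth, subject to three conditions. The label of the root
contains $\Psi$. A label containing $\psi\land\psi'$ contains both conjuncts, and
one containing $\psi\lor\psi'$ contains a disjunct. If
$\forall x\,\psi\in\gamma(\omega)$, then $\psi$ is in the label of every child
of $\omega$.

Consider a labelling $b$ of the same tree that gives the root a set of unary
relation symbols, and each other address a set of variables of the same depth. We
say that $b$ \emph{has} a symbol or variable \emph{at} $\omega$ if it is in the
label of $\omega$ or of an ancestor of $\omega$. For a subformula
$\theta=[\FP\,X,x.\,\psi](y)$, an address at the depth of $X$
\emph{$\theta$-justifies} $b$ if it has a child $\omega$ such that $b$ has $x$ at
$\omega$ and $\psi\in\gamma(\omega)$. We call $b$ a \emph{point} of $\gamma$ if
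the following hold.
\begin{enumerate} \setlength{\itemsep}{0em}
\item[(P1)] For each subformula $\forall x\,\psi$, every address of its depth has
  a child at which $b$ has $x$.
\item[(P2)] Suppose that $b$ has $y$ at $\omega$. If $\gamma(\omega)$ contains
  $P(y)$ or $X(y)$, then $b$ has $P$ or $X$, respectively, at $\omega$. If it
  contains $\lnot P(y)$ or $x\neq y$, then $b$ does not have $P$ or $x$,
  respectively, at $\omega$.
\item[(P3)] If $\theta=[\FP\,X,x.\,\psi](y)$ is in $\gamma(\omega)$ and $b$ has
  $y$ at $\omega$, then some child of $\omega$ $\theta$-justifies $b$.
\item[(P4)] If $\theta$ binds $X$ and $X\in b(\omega)$, then $b$ is
  $\theta$-justified by $\omega$ itself when $\theta$ is a $\GFP$, and by an
  earlier sibling of $\omega$ when $\theta$ is an $\LFP$.
\end{enumerate}
The points of $\gamma$ are the nodes of a finite, possibly empty, graph
$G(\gamma)$. In it, $P(b)$ holds if $b$ has $P$. The edge $E(b,b')$ is present
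unless some $\gamma(\omega)$ contains a formula $\lnot E(x,y)$ such that $b$ has
$x$ and $b'$ has $y$ at $\omega$.

Being a certificate, a point, or an edge depends only on the type of $\gamma$,
$(\gamma,b)$, or $(\gamma,b,b')$. Indeed, read from the root downwards, all the
conditions are built from properties of labels by Boolean operations and the
constructs `some child satisfies $A$' and `each child satisfying $A$ has an
earlier sibling satisfying $B$'. Both constructs are determined by the outline.
In particular, pullback preserves certificates, points and edges.

\begin{lemma} \label{lem_cert}
$\Psi$ has a finite serial model if and only if some $G(\gamma)$ has a nonempty
serial induced subgraph.
\end{lemma}
\begin{proof}
\emph{`If':} We show that every nonempty induced subgraph $H$ of $G(\gamma)$
satisfies $\Psi$. Let $X_\omega$ be the set of nodes of $H$ that have $X$ at
$\omega$. We claim that every $\psi\in\gamma(\omega)$ holds in $H$ when each free
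$X$ is interpreted by $X_\omega$, and each free $y$ by a node that has $y$ at
$\omega$. The proof is by induction on $\psi$. Literals are covered by (P2) and
the definition of edges, connectives are immediate, and $\forall$ is covered
by (P1).

Let $\theta=[\FP\,X,x.\,\psi](y)$ be in $\gamma(\omega)$. Let $\Phi$ be the
monotone operator of $\theta$ under the given interpretation, and let $Z$ be its
least or greatest fixpoint, as appropriate. By the induction hypothesis, a node
$\theta$-justified by a child $\omega'$ of $\omega$ lies in $\Phi(X_{\omega'})$.
For a $\GFP$, (P4) gives $X_{\omega'}\subseteq\Phi(X_{\omega'})$, and hence
$X_{\omega'}\subseteq Z$. For an $\LFP$, (P4) gives
$X_{\omega'}\subseteq\bigcup_{\omega''<\omega'}\Phi(X_{\omega''})$, and
$X_{\omega'}\subseteq Z$ follows by induction along the siblings. In both cases
(P3) puts the value of $y$ in some $\Phi(X_{\omega'})\subseteq Z$.

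\emph{`Only if':} Take a serial model with nodes $[N]$, and identify the
addresses of $S_N$ with sequences over $[N]$. An address
$\omega=(\omega_1,\dots,\omega_k)$ gives values to the variables of depth
$i\leq k$, from the outside in. A first-order variable gets $\omega_i$. A $\GFP$
variable gets its greatest fixpoint. An $\LFP$ variable gets stage $\omega_i-1$
of its iteration, stage $0$ being empty.

Let $\gamma(\omega)$ consist of the subformulas of depth $k$ that are true under
these values. This is a certificate. For a node $a$, let $b_a$ label the root
with the unary relations true of $a$, and any other $\omega$ with the variables
of its depth whose value is, or contains, $a$. Then $b_a$ is a point. For an
$\LFP$, (P3) holds because stage $N$ is the fixpoint, and (P4) holds with the
immediately preceding sibling. The other conditions are clear. An edge $E(a,a')$
yields $E(b_a,b_{a'})$, because $\gamma$ contains only true formulas. So the
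points $b_a$ induce a serial subgraph.
\end{proof}


\section{Algorithm for finite satisfiability} \label{sec_alg}

Given $\varphi$, let $\Psi=\Psi_\varphi$. A \emph{selector} $\sigma$ assigns a
binary relation symbol to every type of a pair $(\gamma,b)$. For a certificate
$\gamma$, let $D_\sigma(\gamma)$ be the digraph on the points of $\gamma$ with an
arc from $b$ to $b'$ if $E(b,b')$ holds for $E=\sigma(\tp(\gamma,b))$. Pullback
preserves these arcs. We call $\sigma$ a \emph{refutation} if $D_\sigma(\gamma)$
has no cycle, not even a loop, for any certificate $\gamma$ on any tree.

There are finitely many selectors. The algorithm tests each of them, and declares
$\varphi$ finitely satisfiable if none is a refutation. In view of
Proposition~\ref{prop_reduction}, we need the following.

\begin{proposition} \label{prop_refutation}
$\Psi$ has no finite serial model if and only if it has a refutation. It is
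decidable whether a given selector is a refutation.
\end{proposition}

If $\Psi$ has a finite serial model, then by Lemma~\ref{lem_cert} some
$G(\gamma)$ has a nonempty serial subgraph. For any $\sigma$, this subgraph
contains a cycle of $D_\sigma(\gamma)$. So there is no refutation.

\subsection{From the absence of models to a refutation}

Suppose that $\Psi$ has no finite serial model. Fix $M$. Take $T$ from
Lemma~\ref{lem_ramsey}, with the labels used by pairs $(\gamma,b)$ as $C$ and the
binary relation symbols as colours.

Let $\gamma$ be a certificate on $T$. By Lemma~\ref{lem_cert}, no nonempty
induced subgraph of $G(\gamma)$ is serial. We can therefore delete all points,
one at a time, so that each point $b$, when its turn comes, lacks an
$E$-successor for some $E$. Record this symbol as $\sigma_T(\gamma,b)$. Every
$\sigma_T(\gamma,b)$-successor of $b$ in $G(\gamma)$ is deleted strictly before
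$b$, so the edges selected by $\sigma_T$ form no cycle. Define $\sigma_T$
arbitrarily on all other labellings.

Lemma~\ref{lem_ramsey} gives a morphism $g:T\to S_M$ and a selector $\sigma_M$
such that
\[
 \sigma_M(\tp(\gamma,b))=\sigma_T(\gamma g,bg)
 \quad\text{for all $(\gamma,b)$ on $S_M$.}
\]
For a certificate $\gamma$ on $S_M$, a cycle of $D_{\sigma_M}(\gamma)$ would pull
back to a cycle of edges selected by $\sigma_T$. So there is no such cycle.

Some selector $\sigma$ equals $\sigma_M$ for infinitely many $M$. Every tree is a
morphic image of $S_M$ for one of these $M$, and cycles pull back. Hence $\sigma$
is a refutation.

\subsection{Recognising a refutation}

Given $\sigma$, let $\Delta$ be the least set of types of triples such that, for
all certificates $\gamma$ and their points,
\begin{itemize} \setlength{\itemsep}{-0.2em}
\item if $b\to b'$ is an arc of $D_\sigma(\gamma)$, then
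  $\tp(\gamma,b,b')\in\Delta$;
\item if $\tp(\gamma,b,b')\in\Delta$ and $b'\to b''$ is an arc of
  $D_\sigma(\gamma)$, then $\tp(\gamma,b,b'')\in\Delta$.
\end{itemize}
An instance of either rule depends only on the joint type of the labellings in
it. So $\Delta$ can be computed by inspecting one labelled tree of each such type.

We claim that $\Delta$ is the set of types of triples $(\gamma,b,b')$ for which
$D_\sigma(\gamma)$ has a nonempty walk from $b$ to $b'$. All these types are in
$\Delta$, by induction on the length of the walk. For the converse, consider an
application of the second rule. Inductively, $(\gamma,b,b')$ has the same type as
a triple $(\gamma_1,b_1,b'_1)$, possibly on another tree, with a walk from $b_1$
to $b'_1$. By Lemma~\ref{lem_amalgam}, the two triples have a common pullback.
There the pullback of the walk is continued by the pullback of the arc
$b'\to b''$. The resulting walk witnesses $\tp(\gamma,b,b'')$.

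Thus $\sigma$ is a refutation exactly if $\Delta$ contains no type of the form
$\tp(\gamma,b,b)$. This proves Proposition~\ref{prop_refutation}. The height $m$
is polynomial in $|\varphi|$, and the number of types is bounded by a tower of
exponentials of height $O(m)$ in $|\Psi|$. We have established Main
Theorem~\ref{thm_main}(a), with the running time announced.


\section{Algorithm for transitive closure} \label{sec_tc}

For parts (b) and (c), the sentence $\Psi_\varphi$ can be replaced by a modal
formula, to which a faster procedure applies. From now on there are no constants.

\paragraph*{Programs}
A \emph{program} $\pi$ denotes a binary relation on the nodes of a graph, and has
a \emph{weight} $n(\pi)$.
\begin{itemize} \setlength{\itemsep}{0em}
\item A \emph{basic} program is a finite automaton with one initial and one final
  state. Each transition follows an $E$-edge forwards or backwards, tests a unary
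  literal, or does nothing. The program relates the ends of accepted paths, and
  its weight is its number of states.
\item A union $\pi_1\cup\dots\cup\pi_r$ has weight $2+\sum_j n(\pi_j)$. A
  transitive closure $\pi^+$ has weight $n(\pi)$.
\item A \emph{conjunctive} program consists of a set $Z$ of variables, a source
  $x_0\in Z$, a target $x_1\in Z$, and atoms $\pi_j(y_j,z_j)$. It relates
  $w(x_0)$ to $w(x_1)$ for each assignment $w$ satisfying all atoms. Its weight
  is $2^{|Z|}\prod_j n(\pi_j)$.
\end{itemize}
By adding variables and identity atoms, we keep conjunctive programs in the
following form. The two variables of each atom differ, and $x_0$ and $x_1$ occur
once each, in different atoms, as a first and as a second argument respectively.

\emph{Box formulas} are built from unary literals, $\bot$ and set variables by
$\land$, $\lor$, the modalities $[\pi]$, and simultaneous monadic least and
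greatest fixpoints without parameters. Let $\|\theta\|$ be the length of $\theta$
plus the weights of all its programs and subprograms.

\begin{theorem} \label{thm_box}
One can decide in time $2^{\|\theta\|^{O(1)}}$ whether a box formula $\theta$
holds at all nodes of some finite serial graph.
\end{theorem}

\paragraph*{Steps}
To each subprogram $\pi$ of $\theta$ we assign at most $n(\pi)$ \emph{states},
among them an initial state $\iota$ and a final state $f$. For each pair of
states $p,q$ we add a binary relation, written $(u,p)\to_\pi(v,q)$, whose members
are called \emph{steps}. Seriality will refer to the old relations only. Steps
are subject to the following \emph{rules}, which extend the product construction
for intersection in~\cite{GLL09}.

Each $\to_\pi$ is reflexive and transitive. A basic program keeps its states, and
every execution of a transition is a step. A union has the states and steps of
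the $\pi_j$, taken disjointly, and new states $\iota,f$ with steps
$(u,\iota)\to(u,\iota_j)$ and $(u,f_j)\to(u,f)$. The program $\pi^+$ has the
states and steps of $\pi$, and the steps $(u,f)\to(u,\iota)$.

Now let $\pi$ be conjunctive. A \emph{cut} $\kappa=(W,c)$ consists of a nonempty
$W\subseteq Z\setminus\{x_1\}$ and a state $c(j)$ of $\pi_j$ for each atom with
exactly one variable in $W$. Such an atom \emph{leaves} $W$ if $y_j\in W$, and
\emph{enters} $W$ otherwise. We use three constructions on cuts.
\begin{itemize} \setlength{\itemsep}{0em}
\item The cut $\kappa_x$ has $W=\{x\}$, initial states on the leaving atoms and
  final states on the entering ones.
\item The cut $(W,c)$ at $u$ \emph{shifts} to $(W,c')$ at $v$ if
  $(u,c(j))\to_{\pi_j}(v,c'(j))$ for all leaving atoms and
  $(v,c'(j))\to_{\pi_j}(u,c(j))$ for all entering atoms.
\item If two cuts have disjoint sets and agree on the atoms between these sets,
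  their \emph{sum} $\kappa+\kappa'$ consists of the union of the sets and the
  remaining states.
\end{itemize}
The states of $\pi$ are the cuts with $x_0\in W$. The initial state is
$\kappa_{x_0}$. The final state has $W=Z\setminus\{x_1\}$ and the final state on
its one leaving atom. For each cut $\kappa$ that is not a state we add a unary
relation $U_\kappa$. The rules are these.
\begin{itemize} \setlength{\itemsep}{0em}
\item $U_{\kappa_x}(u)$ holds for all $u$ and all $x\neq x_0,x_1$.
\item Suppose that $\kappa$ at $u$ shifts to $\kappa'$ at $v$. If $\kappa$ is a
  state, then $(u,\kappa)\to_\pi(v,\kappa')$. Otherwise $U_\kappa(u)$ implies
  $U_{\kappa'}(v)$.
\item Suppose that $U_{\kappa'}(u)$ holds and $\kappa+\kappa'$ is defined. If
  $\kappa$ is a state, then $(u,\kappa)\to_\pi(u,\kappa+\kappa')$. Otherwise
  $U_\kappa(u)$ implies $U_{\kappa+\kappa'}(u)$.
\end{itemize}

\paragraph*{Annotated graphs}
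Two distinct nodes are \emph{adjacent} if some binary relation, old or new, links
them in either direction. A \emph{run} is a sequence of consecutive steps of one
program. A step is \emph{reversible} if its reverse is also a step. A finite
graph with the new relations is \emph{annotated} if
\begin{enumerate} \setlength{\itemsep}{-0.2em}
\item[(A1)] it satisfies all instances of the rules that involve only one node or
  two adjacent nodes; and
\item[(A2)] every step that lies on a cyclic run is reversible.
\end{enumerate}
Let $\hat\pi$ relate $u$ to $v$ if there is a run of $\pi$ from $(u,\iota)$ to
$(v,f)$. Let $\hat\theta$ be $\theta$ with every $[\pi]$ replaced by $[\hat\pi]$.

\begin{proposition} \label{prop_annotated}
$\theta$ holds throughout some finite serial graph if and only if $\hat\theta$
holds throughout some serial annotated graph.
\end{proposition}

Theorem~\ref{thm_box} follows from this and Theorem~\ref{thm_BB}, once we express
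the second condition by a two-variable \muGF\ sentence of size polynomial in
$\|\theta\|$. Seriality and (A1) are guarded first-order conditions. The modality
$[\hat\pi]$ is a simultaneous greatest fixpoint with one component per state. On
a finite graph, (A2) says that no infinite run has infinitely many irreversible
steps. This means that every pair $(u,p)$ lies in $\LFP\,X.\,\GFP\,Y.\,$`all steps
lead to $Y$, and all irreversible steps lead to $X$'.

It remains to remove simultaneous fixpoints without an exponential blow-up. Mark
the nodes by a unary relation, and require that edges and steps join nodes only.
For a system $X_j=\psi_j$, require that each node $u$ has, for each $j$, an
auxiliary element $c$ with $A_j(c,u)$, where $A_j$ is a new relation. Replace
$X_j(v)$ by $\forall c\,(A_j(c,v)\to X(c))$, and define the single variable
$X(c)$ by $\bigwedge_j\forall u\,(A_j(c,u)\to\psi_j(u))$. By induction on stages,
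the new formula implies the old one at every node. The two are equivalent if each
auxiliary element serves just one pair $(j,u)$. All fixpoints occur positively,
so finite satisfiability is preserved.

\subsection{From a model to an annotated graph}

Let $\theta$ hold throughout a finite serial graph. Add the least relations that
satisfy all instances of the rules. Then (A1) holds, and (A2) follows from
transitivity. It suffices to show $\hat\pi\subseteq\pi$, which we do by induction
on $\pi$. Only the conjunctive case needs an argument.

An assignment $w$ of $W$ \emph{realises} $(W,c)$ at $v$ if it satisfies the atoms
inside $W$, and moreover $(w(y_j),\iota)\to_{\pi_j}(v,c(j))$ for leaving atoms
and $(v,c(j))\to_{\pi_j}(w(z_j),f)$ for entering atoms. The assignment
$x\mapsto u$ realises $\kappa_x$ at $u$. Shifts preserve realisation, by
transitivity. Realisations of $\kappa$ and $\kappa'$ at one node combine into a
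realisation of $\kappa+\kappa'$, by transitivity and the induction hypothesis.
So $U_\kappa(v)$ implies that $\kappa$ is realised at $v$, and a run from
$(u,\iota)$ to $(v,\kappa)$ gives a realisation of $\kappa$ at $v$ with
$x_0\mapsto u$. For $\kappa=f$, adding $x_1\mapsto v$ shows $\pi(u,v)$.

\subsection{From an annotated graph to a model}

Let $G$ be an annotated graph that is connected under adjacency. A \emph{cover}
of $G$ is a connected graph with a projection to $G$ that is bijective on the
neighbours of each node, and preserves the atomic types of nodes and of adjacent
pairs. Covers inherit seriality and (A1), and finite covers are annotated. The
universal cover $\tilde G$ is an undirected tree. A finitely generated free group
$F$ acts freely on it with quotient $G$. The finite covers are the quotients of
$\tilde G$ by subgroups of finite index. In particular, finitely many of them
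always have a common finite cover.

The next theorem is equivalent to Ash's theorem on inevitable
graphs~\cite{Ash91}, and the lemma after it is a statement of the same kind.

\begin{theorem}[{\cite[Theorem 3.3]{HL00}}] \label{thm_HL}
Let $H_1,\dots,H_k$ be finitely generated subgroups of a finitely generated free
group $F$. Consider a finite system of equations $xH_i=yaH_i$, with unknowns
$x,y$ and constants $a\in F$. If it has no solution in $F$, then there are
subgroups $L_i\supseteq H_i$ of finite index in $F$ such that it still has no
solution when each $H_i$ is replaced by $L_i$.
\end{theorem}

A \emph{match} of a conjunctive program is an assignment $w$ of its variables
such that $\hat\pi_j(w(y_j),w(z_j))$ holds for every atom.

\begin{lemma} \label{lem_lift}
For each conjunctive subprogram of $\theta$ there is a finite cover $G_1$ of $G$
such that every match in $G_1$ has the same projection to $G$ as some match
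in $\tilde G$.
\end{lemma}
\begin{proof}
Consider a match in a cover, with a run chosen for each atom. Its \emph{scheme}
records the projection of the assignment and, for each run, the sequence of
projections of its irreversible steps. By (A2), no step occurs twice in such a
sequence. So there are finitely many schemes.

Call a \emph{class} a connected component of the reversible steps of some $\pi_j$
in $\tilde G$. The group $F$ permutes the classes. If two pairs in a class $K$
have the same projection, they differ by an element of the stabiliser $H_K$. Thus
$H_K$ acts freely on the connected, locally finite graph $K$ with finite
quotient, and is therefore finitely generated.

Fix a scheme. Choose a lift to $\tilde G$ of the node of each variable and of
each listed step, and give each of these items its own unknown in $F$, by which
it is to be translated. Along each atom, the translated items must be joined by
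reversible steps: the initial pair to the start of the first listed step, the end
of each listed step to the start of the next, and the last end to the final pair.
If no step is listed, the initial pair must be joined to the final one. Each
requirement has the form $xK=yK'$ for fixed classes $K,K'$. Since the scheme
occurs in some cover, $K'=aK$ for some $a\in F$. So the requirement reads
$xH_K=yaH_K$. The scheme occurs in $\tilde G$ exactly if this system has a
solution.

Apply Theorem~\ref{thm_HL} to each scheme whose system has no solution. Let $N$
be a normal subgroup of finite index contained in all the resulting groups $L_K$,
and let $G_1$ be the quotient of $\tilde G$ by $N$. Suppose that one of these
schemes occurs in $G_1$. Choose values of the unknowns so that the translated
items project to that occurrence. Lifting the reversible parts of its runs gives
$xK=nyaK$ for each requirement, with some $n\in N$. Since $N$ is normal,
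$x\in yaNH_K\subseteq yaL_K$. This solves the system modulo the $L_K$, a
contradiction.
\end{proof}

\begin{lemma} \label{lem_tree}
If $w$ is a match of a conjunctive subprogram $\pi$ in $\tilde G$, then
$\hat\pi(w(x_0),w(x_1))$ holds in $\tilde G$.
\end{lemma}
\begin{proof}
By (A1), two consecutive steps that involve at most two nodes can be contracted
into one. As $\tilde G$ is a tree, the run for each atom $j$ can therefore be
made to follow the simple path from $w(y_j)$ to $w(z_j)$. So there are states
$s_j(t)$, for the nodes $t$ of this path, such that $(w(y_j),\iota)$, the
successive pairs $(t,s_j(t))$, and $(w(z_j),f)$ form a run.

Root $\tilde G$ at $w(x_1)$. Let $W_t$ be the set of variables other than $x_1$
that $w$ places in the subtree of $t$. If an atom leaves or enters $W_t$, its
path passes through $t$. For $W_t\neq\emptyset$, the states $s_j(t)$ thus define
a cut $\lambda_t$ with set $W_t$. We claim that there is a run from
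$(w(x_0),\iota)$ to $(t,\lambda_t)$ if $x_0\in W_t$, and that $U_{\lambda_t}(t)$
holds otherwise.

Proceed upwards through the finitely many nodes $t$ concerned. Take the cuts
$\lambda_{t'}$ at the children $t'$ of $t$, and the cuts $\kappa_x$ at $t$ for
the variables $x\neq x_1$ placed at $t$. Each of them shifts to the cut at $t$
with the same set and the states $s_j(t)$. The shifted cuts have sum $\lambda_t$,
so the claim follows from (A1). At the root, $\lambda_t$ shifts to the final
state.
\end{proof}

\begin{lemma} \label{lem_cover}
For every connected annotated $G$ and every subprogram $\pi$ of $\theta$ there is
a finite cover $h:G'\to G$ such that $\pi(u,v)$ in $G'$ implies
$\hat\pi(h(u),h(v))$ in $G$.
\end{lemma}
\begin{proof}
Projections preserve programs, so any finite cover of a suitable cover is again
suitable. We use induction on $\pi$, for all $G$ at once. For a basic program
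take $G$ itself. For a union or a transitive closure, take a cover that is
suitable for all immediate subprograms, and concatenate runs.

For conjunctive $\pi$, take $G_1$ from Lemma~\ref{lem_lift}. The induction
hypothesis, applied to $G_1$, gives a finite cover $G'\to G_1$ suitable for all
the $\pi_j$. An assignment satisfying the atoms in $G'$ projects to a match in
$G_1$. Some match in $\tilde G$ has the same projection to $G$.
Lemma~\ref{lem_tree} gives a run of $\pi$ in $\tilde G$, and its projection is
the required run in $G$.
\end{proof}

Now let $\hat\theta$ hold throughout a serial annotated graph $G$. Passing to a
component, we may assume that $G$ is connected. Take a finite cover $h:G'\to G$
suitable for all programs of $\theta$. It is serial. By induction on subformulas
and on the stages of fixpoints, $\hat\theta$ at $h(u)$ implies $\theta$ at $u$.
This proves Proposition~\ref{prop_annotated}, and with it Theorem~\ref{thm_box}.

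\subsection{From sentences to box formulas}

The proof of Proposition~\ref{prop_reduction} allows two variations without
change. Positive fixpoints may be simultaneous. Also, a positive subformula
$\lnot\delta$, with $\delta$ any formula without fixpoint variables, may be
treated as a leaf. As $(\lnot\delta)^+$ we may then take any formula that, in
every tabloid, holds at $u$ exactly if $\delta$ is false under $[u]$.

The relation $(u,x)\approx(v,y)$ is a basic program with state set $V$. Hence
faithfulness is a conjunction of formulas $[\pi]\bot$, with $\pi$ a conjunctive
program over basic ones. The translation of a guarded quantification
$\forall\bar y\,(\alpha\to\psi)$ is equivalent to $[\pi]\psi^+$, where the
conjunctive program $\pi(u,v)$ says that $P_\alpha(v)$ holds and
$(u,x)\approx(v,x)$ for each free variable $x$ of the quantification. The
positive clauses other than negation produce box formulas as they stand.

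\begin{proof}[Proof of Main Theorem~\ref{thm_main}(b)]
Put the \muGF\ sentence in negation normal form. In the \GNTC\ sentence, replace
each outermost negative subformula $\alpha\land\lnot\psi$ by a new atom
$R(\bar x)$ on the variables of $\alpha$. Add the conjunct
$\forall\bar x\,(\alpha\to R(\bar x)\lor\psi)$, and continue inside $\psi$. This
preserves finite satisfiability. Then rewrite each positive
$[\TC_{\bar x,\bar y}\,\psi](\bar s,\bar t)$ as
\[
 \exists\bar z\,\bigl(\bar z=\bar t\land
   [\LFP\,X,\bar x.\ \bar x=\bar z\lor\exists\bar y\,(\psi\land X(\bar y))](\bar s)\bigr).
\]
The resulting sentence $\varphi$ has polynomial size. Apart from guarded
universal quantifications, its negations are positive subformulas $\lnot\delta$,
with $\delta$ a negation-free \GNTC\ formula.

We translate such a $\delta$ into a positive existential combination
$\delta^\circ$ of program atoms. In every tabloid, $\delta^\circ$ will hold
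exactly if $\delta$ is true under $x\mapsto[\dot x,x]$. The translation commutes
with $\land$, $\lor$ and $\exists$. An atom $\alpha$ with variables $\bar y$
becomes $\exists u\,(P_\alpha(u)\land u.\bar y\approx\bar y)$. A closure
$[\TC_{\bar x,\bar y}\,\delta_1](\bar s,\bar t)$ becomes
\[
 (\bar s=\bar t)^\circ\lor
 \exists uv\,\bigl(u.\bar x\approx\bar s\land\pi^+(u,v)\land v.\bar x\approx\bar t\bigr),
\]
where $\pi(u,v)$ is $\exists\dot{\bar x}\dot{\bar y}\,
(u.\bar x\approx\bar x\land v.\bar x\approx\bar y\land\delta_1^\circ)$. This is
correct by $(*)$, because every tuple on a nonempty $\delta_1$-path is guarded.
In disjunctive normal form, $\pi$ is a union of conjunctive programs. Finally,
let $(\lnot\delta)^+$ be $[\pi_\delta]\bot$, where $\pi_\delta(u,v)$ is obtained
in the same way from
$u=v\land\exists\dot{\bar x}\,(u.\bar x\approx\bar x\land\delta^\circ)$, with
$\bar x$ the free variables of $\delta$.

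Each of these unions has at most exponentially many members. Each member has
polynomially many variables and basic atoms, and uses the program of each
outermost closure inside it at most once. So $\log n(\pi)$ is at most a fixed
polynomial in $|\varphi|$ plus the sum of $\log n(\pi')$ over those programs
$\pi'$. Summing over the at most $|\varphi|$ closures shows that every weight is
$2^{|\varphi|^{O(1)}}$. The same bound holds for the number of relation symbols
and for the length of the resulting box formula. Theorem~\ref{thm_box} now gives
a doubly exponential running time.
\end{proof}

\begin{proof}[Proof of Main Theorem~\ref{thm_main}(c)]
Name all subformulas by unary relations, and convert the PDL programs into
automata $\mathcal B$ over edges, converse edges and tests of these names. We get
a sentence of polynomial size. It is a conjunction of $\exists x\,P(x)$, of
universally quantified Boolean constraints on the names, and of sentences
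\[
 \forall x\,(P(x)\to\delta(x))\quad\text{and}\quad
 \forall x\,(x=x\to P(x)\lor\lnot\delta(x)).
\]
Here $\delta(x)$ says that some path accepted by $\mathcal B$ starts at $x$, or
that some such path starts and ends at $x$.

A positive $\delta$ is expressed by a simultaneous least fixpoint with one
component per state of $\mathcal B$. It needs three variables, one of them a
parameter that stores the starting point. So $|V|=3$, and there are polynomially
many relation symbols.

For $\lnot\delta$, note that `some accepted path of $\frakA(G)$ leads from
$[u,x]$ to $[v,x]$' is a basic program $\pi$. Its states pair a state of
$\mathcal B$ with a variable. Its transitions either follow a generator of
$\approx$, or simulate a transition of $\mathcal B$ by testing a label
$P_\alpha$. We take $[\pi]\bot$ as $(\lnot\delta)^+$ or, for a loop,
$[\pi(u,v)\land u=v]\bot$.

All conjunctive programs in the resulting box formula have a bounded number of
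variables and atoms, and their atoms are basic. So $\|\theta\|$ is polynomial,
and Theorem~\ref{thm_box} gives an exponential running time.
\end{proof}

\noindent
All three parts of Main Theorem~\ref{thm_main} are now proved.


\end{document}
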